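# Large data scattering for semilinear wave equations in the sharp range of powers

Claude

*Autonomous unpublished manuscript*

## 1. Main results

Our aim is to find, in every dimension $n\ge2$ and with no assumption of smallness or symmetry, the powers for which wave equations with a repulsive nonlinearity have asymptotically free solutions. The main example is
$$\square u+|u|^{p-1}u=0,\qquad u(0,x)=f(x),\quad \partial_tu(0,x)=g(x),\tag{1.1}$$
where $p>1$ and $f,g\in C_0^\infty(\mathbb R^n)$ are real or complex. Throughout we set
$$q=p+1,\qquad a=(n-1)(p-1)/2 .$$
The nonlinearity has short range if $a>1$, that is, if $p>p_0=(n+1)/(n-1)$. The conformal power $p_{\rm conf}=(n+3)/(n-1)$ corresponds to $a=2$. Writing $\partial u=(\partial_tu,\nabla_xu)$, we ask when there is a finite energy solution of $\square u_+=0$ such that
$$\|\partial u(t)-\partial u_+(t)\|_{\dot H^{s-1}(\mathbb R^n)}\to0,\qquad t\to+\infty.\tag{1.2}$$
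Here $s=1$ gives the energy norm and $s=1/2$ the Lorentz-invariant norm.

If $p\le p_{\rm conf}$, $u$ denotes the unique global solution of finite energy [3]. If $p>p_{\rm conf}$, we replace the nonlinearity by
$$N_k(u)=\min(|u|,k)^{p-p_{\rm conf}}|u|^{p_{\rm conf}-1}u$$
and let $u$ be any weak solution obtained along a sequence $k\to\infty$, as in [14]. This is again the unique finite energy solution if $(n-2)p<n+2$. For large powers weak solutions cannot be avoided, since smooth ones may blow up [11].

We first recall what was known. Georgiev, Lindblad and Sogge [2] constructed small global solutions in a weighted $L^{p+1}$ space for $p_c<p\le p_{\rm conf}$. Here $p_c$ is the Strauss exponent, given by $(a-1)p=1$. Their argument ignores the sign of the nonlinearity, and so cannot go below $p_c$.

For large data, scattering for (1.1) was proved by Strauss [13] and Ginibre and Velo [4], using the conformal identity. Hidano [6] reached some powers below $p_{\rm conf}$. Yang [18] and, for $n=2$, Wei and Yang [17] then proved (1.2) for energy-subcritical powers
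$$p>\big(1+\sqrt{n^2+4n-4}\,\big)/(n-1),$$
a number which exceeds $p_c$. With pointwise estimates they also reached $p>2\sqrt5-1$ for $n=2$ and $p>2.3542$ for $n=3$ ([17], [19]). More is known for radial data, from work of Shen and his collaborators. In the other direction, it has been understood since Glassey's paper [5] that scattering should fail when $p\le p_0$.

We shall show that $p_0$ is the true threshold. This is the counterpart for waves of the theorem of Tsutsumi and Yajima [16] on the Schrödinger equation.

**Theorem 1.1.** *Let $n\ge2$ and let $u$ solve (1.1). If $p>p_0$, there is a free wave $u_+$ of finite energy such that (1.2) holds for*
$$\max(1-a/2,\,0)<s<1,\tag{1.3}$$
*and in particular for $1/2\le s<1$. If $1<p\le p_0$ and (1.2) holds for some $0<s\le1$, then $\partial u_+=0$.*

The charge $\operatorname{Im}\int\bar u\,\partial_tu\,dx$ is conserved and is bounded by $\|\partial u\|_{\dot H^{-1/2}}^2$. A solution of nonzero charge therefore cannot tend to zero in this norm. Consequently, *(1.2) holds with $s=1/2$ for all data if and only if $p>p_0$.*

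We also obtain the energy norm in a range which contains that of [2] in every dimension. Let $p_*$ be the root in $(p_0,p_{\rm conf})$ of
$$(a-1)(p-1)=(2-a)^2 .\tag{1.4}$$
The equation for $p_c$ is $(a-1)(p-1)=2-a$, so $p_*<p_c$.

**Theorem 1.2.** *If $p_*<p<p_{\rm conf}$, then $\|\partial u(t)-\partial u_+(t)\|_{L^2}=O(t^{-\varepsilon})$ for some $\varepsilon>0$.*

For $n=2$, $p_*$ is the exponent of [17]. For $n=3$ it is $7/3$, and for $n=4$ it is $1.929\ldots$, as against $2.097\ldots$ in [18]. We have not proved (1.2) with $s=1$ when $p_0<p\le p_*$. In that range it remains possible that energy escapes to infinite frequency, and for large real data we do not know that $u_+\ne0$.

No such loss occurs for the equation with nonlinear damping,
$$\square u+|\partial_tu|^{p-1}\partial_tu=0 .\tag{1.5}$$
Mochizuki and Motai [10] showed that the energy decays if $p\le1+2/n$ and need not decay if $p>p_0$. As far as we know, the intermediate powers have remained open for large data; see [7] for small data when $n=2$. Our method closes this gap.

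**Theorem 1.3.** *Let $n\ge2$, $p>1$, and let $u$ solve (1.5) with arbitrary data in $H^1\times L^2$. If $p\le p_0$, the energy of $u$ tends to zero. If $p>p_0$, then (1.2) holds with $s=1$.*

To explain the method, recall that the iteration in [2] uses a weighted estimate for $w$ in $L^q$ in terms of $\square w$ in the dual space $L^{q'}$. We use the same pair of spaces, but we do not estimate one norm by the other. For a repulsive nonlinearity both norms are finite a priori, and this alone turns out to force scattering.

**Theorem 1.4.** *Let $n\ge2$ and $2\le q<\infty$. Suppose that $\partial w\in C([0,\infty);L^2)$ and*
$$\partial_tw\in L^q(\mathbb R^{1+n}_+),\qquad \square w\in L^{q'}(\mathbb R^{1+n}_+).\tag{1.6}$$
*Then there is a free wave $w_+$ with $\|\partial w(t)-\partial w_+(t)\|_{L^2}\to0$. If $q\le2n/(n-1)$, then $\partial w_+=0$.*

Theorem 1.3 follows at once. Indeed, by Lions and Strauss [9], (1.5) has a unique global solution with $\partial u\in C([0,\infty);L^2)$ and $\partial_tu\in L^{p+1}(\mathbb R^{1+n}_+)$. So (1.6) holds, and $p_0+1=2n/(n-1)$.

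For (1.1) we need two a priori bounds. From now on we translate time, so that the data of (1.1) are given at $t=R\geq2$ and $u=0$ for $|x|>t-1$. Let $D=\sqrt{-\Delta}$ and $P_\lambda=\beta(D/\lambda)$, where $\beta$ is smooth and real, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

**Proposition 1.5.** *Let $u$ solve (1.1), and let $0<b<2$, $b\le a$. Then for $t\ge R$*
$$\int|u(t,x)|^q\,dx\le Ct^{-b}.\tag{1.7}$$
*If also $b>1$, then for all $\lambda>0$*
$$\|P_\lambda\partial u(t)\|_{2}\le C\lambda^{b/2}.\tag{1.8}$$

Let us see how these results give Theorem 1.1.

*Proof of Theorem 1.1 for $p>p_0$.* Given $s$ as in (1.3), choose $1<b<2$ with $b\le a$ and $s>1-b/2$. Fix $\lambda$ and put $w=P_\lambda u$. By (1.7),
$$\|w(t)\|_q\le Ct^{-b/q},\qquad\|\square w(t)\|_{q'}\le Ct^{-b/q'}.$$
Since $\partial_t^2w=\Delta w+\square w$, Bernstein's inequality gives $\|\partial_t^2w(t)\|_q\le C_\lambda t^{-b/q}$. The same bound holds for
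$$\partial_tw(t)=w(t+1)-w(t)-\int_0^1(1-h)\,\partial_t^2w(t+h)\,dh .$$
As $b>1$, Theorem 1.4 applies to $w$.

Let $H(t)$ be the result of evolving $\partial u(t)$ back to time zero by the free flow. This flow commutes with Fourier multipliers and preserves $|\widehat{\partial u}(\xi)|$. We have just shown that $\hat H(t)$ converges in $L^2(|\xi|\le\lambda)$ for every $\lambda$. The energy is bounded, so the limit belongs to $L^2$ and defines $u_+$. Finally, the energy bound and (1.8) give, uniformly in $t$,
$$\int_{|\xi|\ge\lambda}|\xi|^{2s-2}|\hat H|^2d\xi\le C\lambda^{2s-2},\qquad \int_{|\xi|\le\mu}|\xi|^{2s-2}|\hat H|^2d\xi\le C\mu^{2s-2+b}.$$
These tend to zero as $\lambda\to\infty$ and $\mu\to0$, which proves (1.2). ∎

The rest of the paper is arranged as follows. We prove (1.7) in §2, Theorem 1.4 in §3, Theorem 1.2 in §4, and (1.8) in §5. The main new step is in §3. The norms in (1.6) control the energy uniformly in time, and rotations and dilations act continuously on them. We may therefore average $w$ over these symmetries, at the cost of an error which stays small for all time. After averaging, $w$ can be treated as if it were radial.

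We close this section with the other half of Theorem 1.1, adapting the argument of [5].

*Proof of Theorem 1.1 for $p\le p_0$.* Let $d=n-1$. On $\Sigma=[-m,m]\times S^{n-1}$, with $m$ arbitrary, put
$$U_t(\rho,\omega)=t^{d/2}u(t,(t+\rho)\omega).$$
By Friedlander's theorem [1], $t^{d/2}\partial_ru_+(t,(t+\rho)\omega)$ converges in each $L^2(\Sigma)$ to a function $Z$ with $2\|Z\|^2_{L^2(\mathbb R\times S^{n-1})}=\|\partial u_+\|_2^2$.

For every $\lambda$, (1.2) gives $\|\nabla P_\lambda(u-u_+)\|_2\to0$, while $\|(1-P_\lambda)(u-u_+)\|_2\le C/\lambda$. By Poincaré's inequality in $\rho$, the difference between $U_t$ and its mean in $\rho$ therefore converges in $L^2(\Sigma)$ to a primitive of $Z$. Since $U_t=0$ for $\rho\ge0$, the means converge too. Thus $U_t\to U$ in $L^2(\Sigma)$, where $\partial_\rho U=Z$. By (1.7) with $b=a$, $U_t$ is bounded in $L^q(\Sigma)$. Hence $|U_t|^{p-1}U_t\to|U|^{p-1}U$ in $L^1(\Sigma)$.

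Now take $\Phi\in C_0^\infty(\mathbb R\times S^{n-1})$ and $\phi=r^{-d/2}\Phi(r-t,\omega)$, so that $\|\square\phi\|_2=O(t^{-2})$. The function $J(t)=\int(\phi\,\partial_tu-u\,\partial_t\phi)\,dx$ is bounded for large $t$, and
$$J'(t)=-t^{-a}\Big(\iint|U|^{p-1}U\,\Phi\,d\rho\, d\omega+o(1)\Big)+O(t^{-2}).$$
Since $a\le1$, the double integral must vanish. As $\Phi$ is arbitrary, $U=0$. So $Z=0$ and $\partial u_+=0$. ∎

## 2. Null planes and bounds for the potential energy

The estimate (1.7) is due to Wei and Yang [17] when $n=2$. Closely related bounds for $n\ge3$ are in [18]. We give a proof in all dimensions using the vector field of [17], because we also need the following consequence of it. Let
$$Mu=t\,\partial_tu+x\cdot\nabla_xu+(n-1)u .$$

**Proposition 2.1.** *If $0<b<2$ and $b\le a$, then (1.7) holds, and*
$$\|u(t)\|_2+\|Mu(t)\|_2\le Ct^{1-b/2}.\tag{2.1}$$

By Fatou's lemma and weak lower semicontinuity, it suffices to prove uniform bounds for solutions of $\square u+N(u)=0$. Here $N(u)=|u|^{p-1}u$ if $p\le p_{\rm conf}$, and $N=N_k$ otherwise. In both cases $N$ is the gradient of a function $G\ge0$ with $G(0)=0$, and, with $d=n-1$,
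$$\operatorname{Re}\,\bar uN(u)\ge(2+2b/d)\,G(u).\tag{2.2}$$

We first record the regularity that we need. Let $Q=2(n+1)/(n-1)$. The Strichartz estimates ([15], [8]) state that
$$\|e^{\pm itD}\phi\|_{L^Q}\le C\|D^{1/2}\phi\|_2,\qquad\Big\|\int_{-\infty}^te^{\pm i(t-t')D}D^{-1}F(t')\,dt'\Big\|_{L^Q}\le C\|F\|_{L^{Q'}}.\tag{2.3}$$

**Lemma 2.2.** *For such $N$, both $u$ and $\partial u$ belong to $L^Q([R,T]\times\mathbb R^n)$ for every $T$.*

*Proof.* By Sobolev's theorem $u\in L^\infty([R,T];L^Q)$. A spatial difference quotient $v$ of $u$ satisfies $|\square v|\le V|v|$. Since $(p_{\rm conf}-1)(n+1)/2=Q$ and the supports are bounded, $V$ is bounded in $L^\infty_tL_x^{(n+1)/2}$, uniformly in the step.

Divide $[R,T]$ into intervals on which $\|V\|_{L^{(n+1)/2}}$ is small. Then (2.3) and Hölder's inequality bound $\|v\|_{L^Q}$ uniformly, one interval at a time. Hence $\nabla u\in L^Q$ and $D(N(u))\in L^{Q'}$. Duhamel's formula and (2.3) now give $\partial_tu\in L^Q$. ∎

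If $u_\delta$ is a mollification of $u$ in $x$, then $\square u_\delta+N(u_\delta)\to0$ in $L^{Q'}$, while $u_\delta$ and $\partial u_\delta$ stay bounded in $L^Q$. We may therefore compute as if $u$ were smooth.

*Proof of Proposition 2.1.* Write $x=(x_1,y)$ with $y\in\mathbb R^d$, and set
$$\sigma=t-x_1,\qquad L=\partial_t+\partial_1,\qquad\underline L=\partial_t-\partial_1,\qquad Y=y\cdot\nabla_y+d/2 .$$
Then $L\sigma=0$, $\underline L\sigma=2$, $\square=L\underline L-\Delta_y$, and $1\le\sigma\le2t$ on the support of $u$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the real inner product and the norm of $L^2(dy)$. Note that $Y$ is skew-adjoint.

We pair the equation with $2(\sigma^2\underline Lu+|y|^2Lu+2\sigma Yu)$. The linear terms are
$$\begin{aligned}
2\langle L\underline Lu,\sigma^2\underline Lu+|y|^2Lu\rangle&=L\|\sigma\underline Lu\|^2+\underline L\|yLu\|^2,\\
4\sigma\langle L\underline Lu,Yu\rangle&=\underline L\big(2\sigma\langle Lu,Yu\rangle\big)+L\big(2\sigma\langle\underline Lu,Yu\rangle\big)-4\langle Lu,Yu\rangle,\\
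-2\langle\Delta_yu,\sigma^2\underline Lu+2\sigma Yu\rangle&=\underline L\|\sigma\nabla_yu\|^2,\\
-2\langle\Delta_yu,|y|^2Lu\rangle&=L\|\,|y|\nabla_yu\|^2+4\langle Lu,y\cdot\nabla_yu\rangle .
\end{aligned}$$
The two terms which are not derivatives add up to $-2d\langle Lu,u\rangle$. We absorb them by means of
$$\underline L\big(d\sigma\langle Lu,u\rangle\big)-2d\langle Lu,u\rangle=L\big(d\sigma\langle\underline Lu,u\rangle\big).$$
Adding the nonlinear term, we obtain
$$\underline LA+LB=\sigma\int\big((4d+8)G-2d\operatorname{Re}\bar uN(u)\big)\,dy,\tag{2.4}$$
where
$$\begin{aligned}
A&=\|\sigma\nabla_yu+yLu\|^2+2\sigma^2\!\int G\,dy,\\
B&=\|\sigma\underline Lu\|^2+2\langle\sigma\underline Lu,\;y\cdot\nabla_yu+d\,u\rangle+\|\,|y|\nabla_yu\|^2+2\int|y|^2G\,dy .
\end{aligned}$$
Since $\|(Y+d/2)u\|=\|(Y-d/2)u\|\le\|\,|y|\nabla_yu\|$, we have
$$B\ge\|\sigma\underline Lu+y\cdot\nabla_yu+d\,u\|^2.$$

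By (2.2), the right side of (2.4) is at most $4(2-b)\sigma\int G\,dy\le2(2-b)A/\sigma$. Therefore
$$\underline L(\sigma^{b-2}A)+L(\sigma^{b-2}B)\le0,$$
and $\int\sigma^{b-2}(A+B)\,dx_1$ is nonincreasing in $t$. The same holds after reflecting $x_1$. So, for both signs,
$$\int(t\pm x_1)^bG\,dx+(2t)^{b-2}\int\big|(t\pm x_1)(\partial_t\pm\partial_1)u+y\cdot\nabla_yu+d\,u\big|^2dx\le C .$$
The first terms give (1.7). The two expressions inside the absolute value have average $Mu$, which gives the bound for $Mu$. Finally,
$$\operatorname{Re}\int\bar u\,Mu\,dx=\frac t2\frac{d}{dt}\|u\|_2^2+\frac{n-2}2\|u\|_2^2 .$$
Hence $\frac d{dt}\|u\|_2\le Ct^{-b/2}$, and (2.1) follows. ∎

## 3. Rotations, dilations and the linear theorem

We now prove Theorem 1.4. We may assume that $w$ is real, and we identify functions which differ by a constant. Let $\mathcal W$ be the space of functions satisfying the hypotheses, with norm
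$$\|w\|_{\mathcal W}=\|\partial w(0)\|_2+\|\partial_tw\|_{L^q}+\|\square w\|_{L^{q'}} .$$
The identity
$$\|\partial w(t)\|_2^2=\|\partial w(0)\|_2^2+2\int_0^t\!\!\int\partial_tw\,\square w$$
holds for $P_\lambda w$, and hence for $w$ on letting $\lambda\to\infty$. It shows that $\|\partial w(t)\|_2$ has a limit as $t\to\infty$, and that
$$\sup_{t\ge0}\|\partial w(t)\|_2\le\|w\|_{\mathcal W}.\tag{3.1}$$
Put $h(t)=e^{-itD}(\partial_tw+iDw)$, so that $\|h(t)\|_2=\|\partial w(t)\|_2$ and $h'(t)=e^{-itD}\square w$. We must show that $h(t)$ converges in $L^2$, and that the limit is zero if $q\le2n/(n-1)$. By (3.1), it is enough to do this for a dense subset of $\mathcal W$.

Let $\chi_k(O)=c_k(n+\operatorname{tr}O)^k$, normalized to have integral one over $SO(n)$. Define
$$T_k\phi(x)=\int_{SO(n)}\big((P_k-P_{1/k})\phi\big)(Ox)\,\chi_k(O)\,dO .$$
These operators are self-adjoint and commute with $D$. The $\chi_k$ form an approximate identity, so the $T_k$ are uniformly bounded and converge strongly to the identity on $L^r$, $1<r<\infty$. Thus $T_kw\to w$ in $\mathcal W$.

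Since $\chi_k$ is a polynomial of degree $k$, so is the function $O\mapsto T_k\phi(\rho Oe_1)$. The restrictions of $T_k\phi$ to spheres about the origin therefore lie in a fixed finite-dimensional subspace of $C^\infty(S^{n-1})$. The same is true of its F\text{o}urier transform.

**The case $q>2n/(n-1)$.** We use a well-known improvement of Strichartz's estimate for radial functions (cf. [12]).

**Lemma 3.1.** *If $q>2n/(n-1)$, then $\|e^{itD}T_k\phi\|_{L^q(\mathbb R^{1+n})}\le C_k\|\phi\|_2$.*

*Proof.* The Fourier transform of $T_k\phi$ is a finite sum of terms $c(\rho)\Theta(\omega)$. Here $\Theta$ is a fixed smooth function, $c$ is supported in $[1/k,2k]$, and $\|c\|_2\le C_k\|\phi\|_2$. Such a term contributes a multiple of
$$\int_0^\infty e^{it\rho}c(\rho)\rho^{n-1}\Big(\int_{S^{n-1}}e^{i\rho x\cdot\omega}\Theta(\omega)\,d\omega\Big)d\rho .$$
By stationary phase and the Hausdorff–Young inequality, its $L^q_t$ norm is at most $C_k(1+|x|)^{-(n-1)/2}\|c\|_2$. This function belongs to $L^q(\mathbb R^n)$. ∎

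By duality,
$$\|T_kh(t_2)-T_kh(t_1)\|_2\le C_k\|\square w\|_{L^{q'}([t_1,t_2]\times\mathbb R^n)} .$$
So $T_kh(t)$ converges for each $k$, which finishes this case.

**The case $q\le2n/(n-1)$.** Here we also average over time translations and dilations. Take $0\le\varphi\in C_0^\infty((0,\delta))$ with integral one, and set
$$z(t)=\int\varphi(\tau)\,T_kw(t+\tau)\,d\tau,\qquad v(t,x)=\int\varphi(\mu-1)\,z(\mu t,\mu x)\,d\mu .$$
Then $v\to T_kw$ in $\mathcal W$ as $\delta\to0$. It is therefore enough to show that $\|\partial v(t)\|_2\to0$.

We have $\partial_tz,\partial_t^2z\in L^q$, and also $\square z\in L^q$ by Young's inequality. Hence $\Delta z\in L^q$. The spatial frequencies of $z$ lie in an annulus, so $z,\nabla z\in L^q$ and $\|z(t)\|_2$ is bounded. These properties pass to $v$.

Let $S=t\partial_t+r\partial_r$, and let $\nabla_\omega$ be the gradient on the unit sphere. Integration by parts in $\mu$ expresses $Sv$ as a superposition of dilates of $z$. Together with the finite angular dependence, this gives
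$$v,\ \partial v\in L^q,\qquad \square v\in L^{q'},\qquad\|v(t)\|_2+\|Sv(t)\|_2+\|\nabla_\omega v(t)\|_2\le C.\tag{3.2}$$

We shall deduce that the energy of $v$ stays within a bounded distance of the light cone. With $\partial_\pm=\partial_t\pm\partial_r$ we have
$$(t+r)\partial_+v=2Sv-(t-r)\partial_-v,\tag{3.3}$$
and consequently
$$|\nabla v|^2-(\partial_tv)^2=\frac{t-r}{t+r}(\partial_-v)^2+\frac{|\nabla_\omega v|^2}{r^2}-\frac{2\,Sv\,\partial_-v}{t+r}.\tag{3.4}$$

Let $\chi$ be smooth, odd and nondecreasing, and equal to $1$ on $[1,\infty)$. Multiply $\square v$ by $\chi(t-r)v$ and integrate over $T\le t\le2T$. We obtain
$$\iint\chi\,\big(|\nabla v|^2-(\partial_tv)^2\big)=\iint\chi\, v\,\square v+\iint\chi'\,v\,\partial_+v-\Big[\int\chi\, v\,\partial_tv\,dx\Big]_T^{2T}.$$
By (3.2) and (3.3), the right side is bounded independently of $T\ge1$.

Now insert (3.4) on the left. Its last term contributes $O(1)$. The angular term contributes negatively only where $r>t$, and there its integral is $O(1/T)$. Using (3.3) once more to estimate $\partial_+v$, we conclude that
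$$\int_T^{2T}\!\!\int_{|t-r|\ge1}\frac{|t-r|}{t+r}\,|\partial v|^2\,dx\,dt\le C .$$
For $1\le\rho\le T$, the region $|t-r|\ge\rho$ thus contributes at most $CT/\rho$ to $\int_T^{2T}\|\partial v\|_2^2\,dt$. By Hölder's inequality, the remaining region contributes at most
$$C(\rho T^n)^{1-2/q}\,\|\partial v\|^2_{L^q(t\ge T)}=o(T),$$
because $n(1-2/q)\le1$. Hence $\lim_{t\to\infty}\|\partial v(t)\|_2^2\le C/\rho$ for every $\rho$. This completes the proof of Theorem 1.4. ∎

## 4. Strichartz estimates and bounds for high frequencies

In this section we prove Theorem 1.2. Thus $1<a<2$, and (1.7) holds with $b=a$. Let $F=|u|^{p-1}u$. By Duhamel's formula, it suffices to prove that for large $T$
$$\Big\|\int_T^te^{\pm it'D}F(t')\,dt'\Big\|_2\le CT^{-\varepsilon},\qquad T\le t\le2T .\tag{4.1}$$

All space-time norms below are taken over $[T,2T]\times\mathbb R^n$. For $\lambda\in2^{\mathbb Z}$ write $u_\lambda=(P_\lambda-P_{\lambda/2})u$, and similarly for other functions. Set
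$$\tau=\frac{2-a}{2q}\in(0,1/2),\qquad\text{so that}\qquad\frac1q=\frac{2\tau}2+\frac{1-2\tau}Q .$$
Interpolating between (2.3) and the trivial $L^2$ bounds, we get
$$\|e^{\pm itD}\phi_\lambda\|_{L^q}\le C\lambda^{1/2}(T/\lambda)^\tau\|\phi\|_2 .\tag{4.2}$$
In the same way, since the energy is bounded,
$$\|u_\lambda\|_{L^q}\le C\lambda^{-1/2}(T/\lambda)^\tau+C(T/\lambda)^{2\tau}\|F_\lambda\|_{L^{q'}} .\tag{4.3}$$

We shall use (1.7) below the frequency $\Lambda=T^{a-1}$, and (4.3) above it. By (1.7), $\|u\|_{L^q}\le C\Lambda^{-1/q}$. The relevant small parameter is
$$\eta=(T/\Lambda)^{2\tau}\Lambda^{-(p-1)/q}=T^{-2\varepsilon},\qquad\varepsilon=\frac{(a-1)(p-1)-(2-a)^2}{2q}.$$
Our assumption $p>p_*$ says exactly that $\varepsilon>0$.

Let $\kappa=1/2+\tau<1$ and
$$K=\sup_\lambda(\lambda/\Lambda)^\kappa\|u_\lambda\|_{L^q},$$
which is finite by Lemma 2.2. For $y\in\mathbb R^n$,
$$\|u(t,x-y)-u(t,x)\|_{L^q}\le C\sum_\mu\min(1,\mu|y|)\,\|u_\mu\|_{L^q}\le CK(\Lambda|y|)^\kappa .$$
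The kernel of $P_\lambda-P_{\lambda/2}$ has integral zero, so Hölder's inequality gives
$$\|F_\lambda\|_{L^{q'}}\le C\Lambda^{-(p-1)/q}K(\Lambda/\lambda)^\kappa .\tag{4.4}$$
For $\lambda\ge\Lambda$, (4.3) and (4.4) yield
$$(\lambda/\Lambda)^\kappa\|u_\lambda\|_{L^q}\le C\eta^{1/2}\Lambda^{-1/q}+C\eta K .$$
For $\lambda\le\Lambda$, the left side is at most $C\Lambda^{-1/q}$. Thus $K\le C\Lambda^{-1/q}$ when $T$ is large, and
$$\|F_\lambda\|_{L^{q'}}\le C\Lambda^{-p/q}\min\big(1,(\Lambda/\lambda)^\kappa\big).$$
By the dual of (4.2), the left side of (4.1) is at most
$$C\sum_\lambda\lambda^{1/2}(T/\lambda)^\tau\Lambda^{-p/q}\min\big(1,(\Lambda/\lambda)^\kappa\big)\le C\Lambda^{1/2-p/q}(T/\Lambda)^\tau=C\eta^{1/2}.$$
This proves (4.1), and hence Theorem 1.2. ∎

## 5. $L^2$ estimates for low frequencies

It remains to prove (1.8). We may assume that $\lambda\le1/R$, since the energy is bounded. Put $w=P_\lambda u$. We shall use (2.1) and the identity
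$$\partial_tu=t^{-1}(Mu+u)-\operatorname{div}(xu/t).\tag{5.1}$$

Suppose first that $t\le1/\lambda$. If $\phi$ is supported in $|x|\le t$, then
$$\|P_\lambda\phi\|_2\le C\lambda^{n/2}\|\phi\|_1\le C\lambda t\|\phi\|_2 .$$
So (2.1) and (5.1) give $\|\partial w(t)\|_2\le C\lambda t^{1-b/2}\le C\lambda^{b/2}$, as required.

Now let $t\ge1/\lambda$. In (5.1) we may replace $x/t$ by $m(x)=x/\max(t,|x|)$. This function is bounded by one and has Lipschitz constant $1/t$. If $K_\lambda$ is the kernel of $P_\lambda$, the operator $u\mapsto P_\lambda\operatorname{div}(mu)-m\cdot\nabla P_\lambda u$ has kernel
$$\nabla K_\lambda(x-y)\cdot\big(m(y)-m(x)\big).$$
Its norm on $L^2$ is therefore $O(1/t)$. It follows that
$$\|\partial_tw(t)\|_2\le\|\nabla w(t)\|_2+C\lambda^{b/2},\qquad t\ge1/\lambda .\tag{5.2}$$

To bound $\nabla w$, let $v(t)$ be the average of $w$ over $[t,t+1/(4\lambda)]$. By (2.1), $\|\partial v(1/\lambda)\|_2\le C\lambda^{b/2}$. By (1.7),
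$$\|\partial_tv(t)\|_q\le C\lambda t^{-b/q},\qquad\|\square v(t)\|_{q'}\le Ct^{-b/q'} .$$
Since $b>1$, the energy identity gives
$$\|\partial v(t)\|_2^2\le C\lambda^b+C\lambda\int_{1/\lambda}^\infty (t')^{-b}\,dt'\le C\lambda^b .$$
Because $\|\nabla\partial_tw\|_2\le2\lambda\|\partial_tw\|_2$, we conclude that
$$\|\nabla w(t)\|_2\le C\lambda^{b/2}+\tfrac12\sup_{t'\ge1/\lambda}\|\partial_tw(t')\|_2 .$$
The supremum is finite, so this and (5.2) prove (1.8). The proof of Theorem 1.1 is complete. ∎

### Related results for small data

The free waves in Theorems 1.1 and 1.3 are nonzero whenever the data are nonzero and sufficiently small. Let $p>p_0$, let the data be $\delta(f,g)$, and let $u_0$ be the free wave with data $(f,g)$.

By §2 for (1.1), or by the energy identity for (1.5),
$$\|\square u\|_{L^{q'}}=O(\delta^{2p/q})=o(\delta).$$
The dual of Lemma 3.1 then shows that, for fixed $k$, the $L^2$ inner product of $\partial(u-\delta u_0)$ with $\partial T_ku_0$ is $o(\delta)$, uniformly in $t$. Letting $k\to\infty$, the same holds with $\partial u_0$ in place of $\partial T_ku_0$. Since also $\|\partial u(t)\|_2^2\le\delta^2\|\partial u_0\|_2^2+o(\delta^2)$, we obtain
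$$\sup_t\|\partial u(t)-\delta\,\partial u_0(t)\|_2=o(\delta),\qquad\|\partial u_+-\delta\,\partial u_0\|_2=o(\delta).$$
This includes the powers $p_0<p\le p_c$, for which small solutions of $\square u=|u|^p$ can blow up.

## References

1. F. G. Friedlander, *Radiation fields and hyperbolic scattering theory*, Math. Proc. Cambridge Philos. Soc. **88** (1980).
2. V. Georgiev, H. Lindblad and C. D. Sogge, *Weighted Strichartz estimates and global existence for semilinear wave equations*, Amer. J. Math. **119** (1997).
3. J. Ginibre and G. Velo, *The global Cauchy problem for the nonlinear Klein–Gordon equation*, Math. Z. **189** (1985).
4. J. Ginibre and G. Velo, *Conformal invariance and time decay for nonlinear wave equations I, II*, Ann. Inst. H. Poincaré Phys. Théor. **47** (1987).
5. R. T. Glassey, *On the asymptotic behavior of nonlinear wave equations*, Trans. Amer. Math. Soc. **182** (1973).
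6. K. Hidano, *Conformal conservation law, time decay and scattering for nonlinear wave equations*, J. Anal. Math. **91** (2003).
7. S. Katayama, A. Matsumura and H. Sunagawa, *Energy decay for systems of semilinear wave equations with dissipative structure in two space dimensions*, NoDEA **22** (2015).
8. H. Lindblad and C. D. Sogge, *On existence and scattering with minimal regularity for semilinear wave equations*, J. Funct. Anal. **130** (1995).
9. J.-L. Lions and W. A. Strauss, *Some non-linear evolution equations*, Bull. Soc. Math. France **93** (1965).
10. K. Mochizuki and T. Motai, *On energy decay-nondecay problems for wave equations with nonlinear dissipative term in $\mathbb R^N$*, J. Math. Soc. Japan **47** (1995).
11. F. Shao, D. Wei and Z. Zhang, *On blow-up for the supercritical defocusing nonlinear scalar wave equation*, arXiv:2610.19757.
12. J. Sterbenz, *Angular regularity and Strichartz estimates for the wave equation*, Int. Math. Res. Not. (2005).
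13. W. A. Strauss, *Decay and asymptotics for $\square u=F(u)$*, J. Funct. Anal. **2** (1968).
14. W. A. Strauss, *On weak solutions of semi-linear hyperbolic equations*, An. Acad. Brasil. Ci. **42** (1970).
15. R. S. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. **44** (1977).
16. Y. Tsutsumi and K. Yajima, *The asymptotic behavior of nonlinear Schrödinger equations*, Bull. Amer. Math. Soc. **11** (1984).
17. D. Wei and S. Yang, *On the global behaviors for defocusing semilinear wave equations in $\mathbb R^{1+2}$*, Anal. PDE **15** (2022).
18. S. Yang, *Global behaviors of defocusing semilinear wave equations*, Ann. Sci. Éc. Norm. Supér. **55** (2022).
19. S. Yang, *Pointwise decay for semilinear wave equations in $\mathbb R^{3+1}$*, J. Funct. Anal. **283** (2022).
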